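\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qtn}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\mathrm{c}_0}
\newcommand{\coo}{\mathrm{c}_{00}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{abstract}
We prove that every Banach space with uniform normal structure is superreflexive. This answers a question left by the 1984 theorem of Bae and Maluta that such spaces are reflexive. More generally, the normal structure coefficient of a closed convex set is determined by its finite subsets, and if it exceeds $1$ then the set spans a superreflexive space. The proof uses interlaced sums of a wide-$(s)$ sequence which is isometrically equivalent to its convex block bases. We also characterize uniform normal structure by a moment inequality, whose best constant gives the normal structure coefficient of $L_p(\mu;X)$.
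\end{abstract}

\title[Uniform normal structure and superreflexivity]{Uniform normal structure implies superreflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many geometric hypotheses of metric fixed point theory carry a hidden compactness assumption. This paper determines how much compactness is hidden in uniform normal structure. For a bounded convex subset $K$ of a Banach space $X$, let
\[
r(K)=\inf_{z\in K}\sup_{x\in K}\|x-z\|.
\]
The space has \emph{normal structure} if $r(K)<\diam K$ whenever $\diam K>0$. By Kirk's theorem \cite{Ki}, nonexpansive self-maps of nonempty weakly compact convex subsets of such a space have fixed points. The uniform version of the condition was introduced by Gillespie and Williams \cite{GW} and quantified by Bynum \cite{By}.

\begin{defi}[\cite{By,GW}]
Let $C\subset X$ be closed and convex, with more than one point. Its \emph{normal structure coefficient} $N(C)$ is the infimum of $\diam K/r(K)$ over all bounded closed convex sets $K\subset C$ with more than one point. We say that $C$ has \emph{uniform normal structure} if $N(C)>1$.
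\end{defi}

We write $N_f(C)$ for the same infimum taken only over polytopes, that is, convex hulls of finite sets. Thus $1\le N(C)\le N_f(C)$.

Uniform normal structure yields fixed points beyond the nonexpansive class. A map is \emph{uniformly $k$-Lipschitz} if all its iterates are $k$-Lipschitz. Casini and Maluta \cite{CM} proved that if $N(X)>1$ and $k<\sqrt{N(X)}$, then every uniformly $k$-Lipschitz self-map of a nonempty bounded closed convex subset of $X$ has a fixed point; see \cite{JS} for a recent extension. For nonexpansive maps, a recent preprint \cite{OA} shows that reflexivity alone suffices.

The following facts on the isomorphic consequences of the condition are due to Bae, Maluta and Amir.

\begin{thm}[\cite{Am,Ba,Ma}]\label{thm:known}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $N(X)>1$, then $X$ is reflexive.
\item[(ii)] If $N(X)>1$, then $X$ does not contain the spaces $\ell_1^n$ uniformly.
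\item[(iii)] If $X$ is reflexive, then $N(X)=N_f(X)$.
\end{enumerate}
\end{thm}

The conclusions of (i) and (ii) together are weaker than superreflexivity. Indeed, James \cite{J2} constructed a nonreflexive space without almost isometric copies of $\ell_1^3$, and one may take an $\ell_2$-sum of suitable finite-dimensional subspaces of it. On the other hand, the familiar sufficient conditions for $N(X)>1$, such as uniform convexity and uniform smoothness, do imply superreflexivity. Gao and Lau \cite{GL} showed that a space \emph{assumed to be superreflexive} has uniform normal structure exactly when its ultrapowers have normal structure. This leads to a well-known question which, to the best of our knowledge, has been open since the 1980s; see \cite{AK,Am,Pr} for background.

\begin{qtn}\label{qtn:1}
Is every Banach space with uniform normal structure superreflexive?
\end{qtn}

One would like to apply Theorem \ref{thm:known}(i) to an ultrapower of $X$. But only $N_f$ visibly passes to ultrapowers, and (iii) cannot be used until the ultrapower is known to be reflexive. The real task is to show that every nonreflexive space contains \emph{polytopes} whose radius is almost their diameter.

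It does not help to truncate the sequences which witness nonreflexivity. If $(s_i)$ is the summing basis of $\co$, then $\overline{\conv}\{s_i:i\ge1\}$ has radius and diameter $1$. Yet $\conv\{s_1,\dots,s_n\}$ has radius $1/2$, with centre $(s_1+s_n)/2$. Such a sequence separates initial segments from final ones, but a middle term can be close to the convex hull of the other terms.

Our first main result, Theorem \ref{thm:main}, answers Question \ref{qtn:1} affirmatively. It states that $N(C)=N_f(C)$ for every closed convex set $C$, and that the closed linear span of $C-C$ is superreflexive whenever this number exceeds $1$. In particular, $N(X)$ is unchanged by ultrapowers, and $X$ can be renormed to have uniform normal structure if and only if it is superreflexive.

One step of the proof resembles the idea used by Barroso and Ferreira \cite{BF} to construct fixed-point free affine maps. They encode the failure of weak compactness in a wide-$(s)$ sequence $(x_i)$ which is equivalent to a sequence of convex combinations $(1-\alpha_i)x_i+\alpha_ix_{i+1}$. Radii are isometric quantities, so we need an isometric form of this equivalence. Iterating the operation with $\alpha_i=1/2$ in a spreading model gives, in the limit, a wide-$(s)$ sequence $(e_i)$ which is isometrically equivalent to all its convex block bases. The existence of such a sequence is a theorem of Brunel and Sucheston \cite{BS}.

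The new step is to consider the $n$ points
\[
e_j+e_{n+j}+e_{2n+j}+\dots+e_{(m-1)n+j},\qquad 1\le j\le n.
\]
Up to a bounded error, this replaces the linear order of the indices $j$ by a cyclic order, in which every term can be regarded as the first. Interlaced index sets have been used for other purposes by James \cite{J1} and Kalton \cite{Ka}, and the Brunel--Sucheston sequences were applied to metric embeddings in \cite{OR}.

Our second main result, Theorem \ref{thm:moment}, characterizes uniform normal structure by a strengthened Jensen inequality and computes $N(L_p(\mu;X))$ from its best constant.

Section 2 fixes the notation. Section 3 constructs the sequence $(e_i)$, and Section 4 proves the key lemma on interlaced sums. Section 5 collects elementary facts on polytopes. The two main results are stated and proved in Sections 6 and 7.

\section{Notation and basic terminology}

All spaces are nonzero and real; a complex space may be regarded as a real one. We denote by $\coo$ the space of finitely supported real sequences, by $(e_i)$ its unit vectors, and by $S$ the shift $Se_i=e_{i+1}$. We identify $\R^d$ with $\spn\{e_1,\dots,e_d\}$. For $a\in\coo$ put
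\[
\|a\|_1=\sum_i|a_i|,\qquad \sigma(a)=\max_k\Big|\sum_{i\ge k}a_i\Big|.
\]
Note that $\|a\|_1\le 2d\,\sigma(a)$ for $a\in\R^d$.

A \emph{probability vector} is an element of $\coo$ with nonnegative coordinates of sum $1$. We write $u<v$, and call the vectors \emph{successive}, if $\max\supp u<\min\supp v$. A norm on $\coo$ is \emph{spreading} if $\sum a_ie_{k_i}$ and $\sum a_ie_i$ have the same norm whenever $k_1<k_2<\cdots$.

\begin{defi}
A normed space $Z$ is \emph{finitely representable} in $X$ if for every finite-dimensional $F\subset Z$ and every $\eta>0$ there is a linear map $T\colon F\to X$ with $(1-\eta)\|z\|\le\|Tz\|\le\|z\|$ for $z\in F$. The space $X$ is \emph{superreflexive} if every Banach space finitely representable in it is reflexive.
\end{defi}

Finite representability is transitive, and each ultrapower $X_\U$ is finitely representable in $X$.

\begin{defi}[Rosenthal \cite{Ro}]
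A bounded basic sequence $(x_i)$ is \emph{wide-$(s)$} if it dominates the summing basis of $\co$, that is, if for some $\theta>0$
\begin{equation}\label{eq:wide}
\theta\,\sigma(a)\le\Big\|\sum_i a_ix_i\Big\|\qquad(a\in\coo).
\end{equation}
\end{defi}

A bounded sequence with no weakly convergent subsequence has a wide-$(s)$ subsequence \cite{Ro}; see also \cite[Proposition 3.4]{BF}. Hence the unit ball of every nonreflexive Banach space contains a wide-$(s)$ sequence.

We shall look for the following finite configurations.

\begin{defi}\label{def:cyclic}
Let $n\ge2$ and $0<\eps<1$. An $n$-tuple $(y_1,\dots,y_n)$ in a normed space is \emph{$\eps$-cyclic} if $\|y_i-y_j\|\le1$ for all $i,j$ and
\begin{equation}\label{eq:sep}
\dist\big(\conv\{y_j:j\in A\},\ \conv\{y_j:j\notin A\}\big)\ge1-\eps
\end{equation}
for every nonempty interval $A\subsetneq\{1,\dots,n\}$. If \eqref{eq:sep} is required only for singletons $A$, the tuple is called \emph{$\eps$-diametral}.
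\end{defi}

The intervals and their complements are the arcs of the cyclic order on $\{1,\dots,n\}$, which explains the name.

\section{Convex block bases of wide-$(s)$ sequences}

The next proposition is a form of the theorem of Brunel and Sucheston \cite{BS} on equal-signs-additive norms. We include a proof, based on the averaging operator
\[
D=\tfrac12(I+S),\qquad De_i=\tfrac12e_i+\tfrac12e_{i+1}.
\]

\begin{prop}[Brunel--Sucheston]\label{prop:BS}
Let $X$ be a nonreflexive Banach space. There are $\theta>0$ and a norm $\nu$ on $\coo$ such that:
\begin{enumerate}
\item[(a)] $\theta\,\sigma(a)\le\nu(a)\le\|a\|_1$ for all $a\in\coo$;
\item[(b)] $(\coo,\nu)$ is finitely representable in $X$;
\item[(c)] $\nu\big(\sum_{i=1}^d a_iu_i\big)=\nu(a)$ for all $a\in\R^d$ and all probability vectors $u_1<\dots<u_d$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $(x_i)$ in the unit ball of $X$ satisfying \eqref{eq:wide}, and a free ultrafilter $\U$ on $\mathbb N$. For $a\in\R^d$ put
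\[
|a|=\lim_{n_1\to\U}\cdots\lim_{n_d\to\U}\Big\|\sum_{i=1}^d a_ix_{n_i}\Big\|.
\]
Only tuples $n_1<\dots<n_d$ matter in this limit, and zero coefficients may be deleted. So $|\cdot|$ is a well-defined spreading norm on $\coo$ satisfying (a).

It also satisfies (b). Given $\eta>0$, take a finite $\eta$-net of the $\|\cdot\|_1$-unit sphere of $\R^d$. Choosing $n_1<\dots<n_d$ one after another, we can make $\|\sum a_ix_{n_i}\|$ differ from $|a|$ by at most $\eta$ on this net. For every $a\in\R^d$ the difference is then at most $3\eta\|a\|_1\le 6d\eta|a|/\theta$.

For $a\in\R^d$ and arbitrary probability vectors $u_1,\dots,u_d$, define
\[
[a;u_1,\dots,u_d]=\Big|\sum_{i=1}^d a_iS^{k_i}u_i\Big|,
\]
where the $k_i\ge0$ are chosen so that the vectors $S^{k_i}u_i$ are successive. Since $|\cdot|$ is spreading, the value does not depend on this choice, and it is unchanged when each $u_i$ is replaced by $Su_i$. The same $k_i$ can be used for any two given tuples. Hence the expression is convex in $(u_1,\dots,u_d)$, and
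\begin{equation}\label{eq:lip}
\big|[a;u_1,\dots,u_d]-[a;v_1,\dots,v_d]\big|\le\sum_i|a_i|\,\|u_i-v_i\|_1.
\end{equation}
Convexity and shift invariance give
\begin{equation}\label{eq:mono}
[a;Du_1,\dots,Du_d]\le[a;u_1,\dots,u_d].
\end{equation}

Let $w_i^m=S^{(i-1)(m+1)}D^me_1$. For fixed $m$ these are successive probability vectors. Put
\[
\nu_m(a)=\Big|\sum_ia_iw_i^m\Big|=[a;D^me_1,\dots,D^me_1].
\]
Each $\nu_m$ is a spreading norm satisfying (a) and (b). By \eqref{eq:mono}, the $\nu_m$ decrease to a limit $\nu$, which is again a spreading norm satisfying (a). The convergence is uniform on the $\|\cdot\|_1$-unit sphere of each $\R^d$, where $\nu\ge\theta/(2d)$. Thus $\nu$ satisfies (b).

\medskip
\noindent\textbf{Claim.} \emph{$\nu(a)\le[a;u_1,\dots,u_d]$ for all probability vectors $u_1,\dots,u_d$.}

\begin{proof}[Proof of Claim]
Since the binomial coefficients are unimodal,
\[
\|D^m(e_1-e_2)\|_1=2^{1-m}\binom{m}{\lfloor m/2\rfloor}\longrightarrow0.
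\]
Each $u_i-e_1$ is a finite linear combination of shifts of $e_1-e_2$, so $\|D^mu_i-D^me_1\|_1\to0$. By \eqref{eq:lip} and \eqref{eq:mono},
\[
\nu(a)=\lim_m\,[a;D^mu_1,\dots,D^mu_d]\le[a;u_1,\dots,u_d].\qedhere
\]
\end{proof}

To prove (c), let $u_1<\dots<u_d$ be probability vectors. The vector $\sum a_iu_i$ is a convex combination of vectors $\sum a_ie_{k_i}$ with $k_i\in\supp u_i$. Hence $\nu(\sum a_iu_i)\le\nu(a)$. Conversely, for each $m$ the vectors $v_i=\sum_ku_i(k)w_k^m$ are successive probability vectors, and the Claim gives
\[
\nu_m\Big(\sum_ia_iu_i\Big)=\Big|\sum_ia_iv_i\Big|\ge\nu(a).
\]
Letting $m\to\infty$ finishes the proof.
\end{proof}

\section{A lemma on interlaced sums}

We now find cyclic tuples in the space just constructed. Note that property (c) implies that $\nu$ is spreading.

\begin{lem}[Key Lemma]\label{lem:key}
Let $\nu$ be a norm on $\coo$ satisfying \textup{(a)} and \textup{(c)} of Proposition \ref{prop:BS}. Then $(\coo,\nu)$ contains an $\eps$-cyclic $n$-tuple for every $n\ge2$ and $0<\eps<1$.
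\end{lem}

\begin{proof}
Put $d_k=e_{2k-1}-e_{2k}$ and $\beta_m=\nu(d_1+\dots+d_m)$.

\medskip
\noindent\textbf{Case 1:} $\sup_m\beta_m=\infty$. Choose $m$ with $\beta_m\ge2/\eps$, and set
\[
y_j=\sum_{k=0}^{m-1}e_{kn+j}\qquad(1\le j\le n).
\]
For $i<j$, the nonzero coordinates of $y_i-y_j$ are $1,-1,\dots,1,-1$, and there are $2m$ of them. Therefore $\nu(y_i-y_j)=\beta_m$.

Let $A=\{s,\dots,t\}$ be a nonempty proper interval, and consider convex combinations
\[
u=\sum_{j\in A}\lambda_jy_j,\qquad v=\sum_{j\notin A}\mu_jy_j.
\]
For $0\le k<m$ define the probability vectors
\[
u_k=\sum_{j=s}^t\lambda_je_{kn+j},\qquad
v_k=\sum_{j=t+1}^{n}\mu_je_{kn+j}+\sum_{j=1}^{s-1}\mu_je_{(k+1)n+j}.
\]
The support of $u_k$ lies in $[kn+s,\,kn+t]$, and that of $v_k$ lies in $[kn+t+1,\,(k+1)n+s-1]$. Hence
\[
u_0<v_0<u_1<v_1<\dots<u_{m-1}<v_{m-1},
\]
and (c) gives $\nu\big(\sum_k(u_k-v_k)\big)=\beta_m$. Moreover,
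\[
\sum_{k=0}^{m-1}u_k=u,\qquad
\sum_{k=0}^{m-1}v_k=v+\sum_{j=1}^{s-1}\mu_j(e_{mn+j}-e_j).
\]
By (a), the last sum has norm at most $2$. It follows that
\[
\nu(u-v)\ge\beta_m-2\ge(1-\eps)\beta_m.
\]
So $(y_j/\beta_m)_{j=1}^n$ is $\eps$-cyclic.

\medskip
\noindent\textbf{Case 2:} $\beta:=\sup_m\beta_m<\infty$. Here we use James's non-distortion argument for $\co$ \cite{J1}. Since $\nu$ is spreading, every finite sum of distinct $d_k$ has norm at most $\beta$. Thus every finite sum $\sum\pm d_k$ has norm at most $2\beta$. By convexity, the number
\[
M=\sup\Big\{\nu\Big(\sum_kc_kd_k\Big):c\in\coo,\ \max_k|c_k|\le1\Big\}
\]
satisfies $0<M\le2\beta$. Choose $w=\sum_{k=1}^mc_kd_k$ with $|c_k|\le1$ and $\nu(w)\ge(1-\eps/2)M$.

List the nonempty proper intervals of $\{1,\dots,n\}$ as $A_1,\dots,A_L$, and put $w_l=S^{2ml}w$ for $1\le l\le L$. Whenever $|t_l|\le1$ for all $l$,
\begin{equation}\label{eq:upper}
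\nu\Big(\sum_lt_lw_l\Big)\le M.
\end{equation}
If in addition $t_h=1$ for some $h$, then
\begin{equation}\label{eq:lower}
\nu\Big(\sum_lt_lw_l\Big)\ge2\nu(w_h)-\nu\Big(w_h-\sum_{l\ne h}t_lw_l\Big)\ge(1-\eps)M.
\end{equation}
Set $y_j=\sum_{l:\,j\in A_l}w_l$. By \eqref{eq:upper}, $\nu(y_i-y_j)\le M$. If $u\in\conv\{y_j:j\in A_h\}$ and $v\in\conv\{y_j:j\notin A_h\}$, then $u-v=\sum t_lw_l$ with $|t_l|\le1$ and $t_h=1$. By \eqref{eq:lower}, the tuple $(y_j/M)_{j=1}^n$ is $\eps$-cyclic.
\end{proof}

\section{Polytopes in closed convex sets}

The following two lemmas connect these tuples with the coefficients $N_f$ and $N$. Part (iii) of the second is Amir's result from Theorem \ref{thm:known}, whose short proof we recall.

\begin{lem}\label{lem:radius}
If $X$ contains an $\eps$-diametral $n$-tuple, then
\[
1/N_f(X)\ge(1-1/n)(1-\eps).
\]
\end{lem}

\begin{proof}
Let $P$ be the convex hull of the tuple $(y_j)$, so that $0<\diam P\le1$. Given a convex combination $z=\sum\lambda_jy_j$, pick $i$ with $\lambda_i\le1/n$. Then $y_i-z=(1-\lambda_i)(y_i-v)$ for some $v\in\conv\{y_j:j\ne i\}$. Hence $r(P)\ge(1-1/n)(1-\eps)$.
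\end{proof}

\begin{lem}\label{lem:finite}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $Z$ is finitely representable in $X$, then $N_f(Z)\ge N_f(X)$.
\item[(ii)] If $C\subset X$ is closed and convex, with more than one point, and $Y=\overline{\spn}(C-C)$, then $N_f(C)=N_f(Y)$.
\item[(iii)] If $X$ is reflexive, then $N(X)=N_f(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A polytope lies in a finite-dimensional subspace, and an almost isometric linear map almost preserves its radius and its diameter.

(ii) After a translation, $0\in C$ and $Y=\overline{\spn}\,C$. Clearly $N_f(C)\ge N_f(Y)$. Moving each vertex of a polytope by at most $\eta$ changes its radius and diameter by at most $2\eta$. So in computing $N_f(Y)$ it suffices to use polytopes $P\subset\spn C$. Such a $P$ lies in $F=\spn\{c_1,\dots,c_m\}$ for some $c_i\in C$. The set $\conv\{0,c_1,\dots,c_m\}\subset C$ has nonempty interior in $F$, and therefore contains a translate of a positive multiple of $P$. This copy has the same ratio of diameter to radius as $P$.

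(iii) Let $K$ be bounded, closed and convex, and put $\rho=\diam K/N_f(X)$. For every nonempty finite $F\subset K$, the compact set $\conv F$ has a point within distance $\rho$ of all points of $F$. Thus the weakly compact sets $\{z\in K:\|z-x\|\le\rho\}$, $x\in K$, have the finite intersection property. They have a common point, so $r(K)\le\rho$.
\end{proof}

\section{Uniform normal structure in arbitrary Banach spaces}

We can now answer Question \ref{qtn:1}.

\begin{thm}\label{thm:main}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] If $X$ is not superreflexive, then it contains an $\eps$-cyclic $n$-tuple for every $n\ge2$ and $0<\eps<1$, and $N_f(X)=1$.
\item[(ii)] If $C\subset X$ is closed and convex, with more than one point, and $Y=\overline{\spn}(C-C)$, then
\[
N(C)=N_f(C)=N(Y).
\]
If this number exceeds $1$, then $Y$ is superreflexive.
\end{enumerate}
In particular, every Banach space with uniform normal structure is superreflexive.
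\end{thm}

\begin{proof}
(i) Some nonreflexive Banach space is finitely representable in $X$. Applying Proposition \ref{prop:BS} to it, we obtain a norm $\nu$ satisfying (a) and (c) such that $(\coo,\nu)$ is finitely representable in $X$. By Lemma \ref{lem:key}, $(\coo,\nu)$ contains an $(\eps/2)$-cyclic $n$-tuple $(y_j)$. Choose a linear map $T$ from its span into $X$ with
\[
(1-\eps/2)\,\nu(y)\le\|Ty\|\le\nu(y).
\]
Then $(Ty_j)$ is $\eps$-cyclic. Since cyclic tuples are diametral, Lemma \ref{lem:radius} gives $N_f(X)=1$.

(ii) A translate of $C$ lies in $Y$. By Lemma \ref{lem:finite}(ii),
\[
1\le N(Y)\le N(C)\le N_f(C)=N_f(Y).
\]
If $N_f(Y)=1$, all these numbers equal $1$. If $N_f(Y)>1$, then $Y$ is superreflexive by (i). It is therefore reflexive, and Lemma \ref{lem:finite}(iii) gives $N(Y)=N_f(Y)$.
\end{proof}

\begin{rmk}
A polytope $P$ with $n$ vertices satisfies $r(P)\le(1-1/n)\diam P$, as its barycentre shows. By (i) and the proof of Lemma \ref{lem:radius}, this bound is optimal for each $n$ in every non-superreflexive space.

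One cannot replace intervals by arbitrary subsets in (i). If \eqref{eq:sep} held for all nonempty proper $A$, then $\|\sum c_k(y_{2k-1}-y_{2k})\|\ge(1-\eps)\sum|c_k|$ for all scalars $c_k$. For $n=6$ and small $\eps$ this is impossible in the nonreflexive space of \cite{J2}.
\end{rmk}

\begin{cor}\label{cor:super}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] $X$ has an equivalent norm with uniform normal structure if and only if it is superreflexive.
\item[(ii)] $N(Z)\ge N(X)$ for every Banach space $Z$ finitely representable in $X$. In particular, $N(X_\U)=N(X)$ for every ultrapower.
\item[(iii)] If $N(X)>1$, $k<\sqrt{N(X)}$ and $Z$ is as in \textup{(ii)}, then every uniformly $k$-Lipschitz self-map of a nonempty bounded closed convex subset of $Z$ has a fixed point.
\end{enumerate}
\end{cor}

\begin{proof}
Superreflexivity is an isomorphic invariant, so one direction of (i) is Theorem \ref{thm:main}. Conversely, a superreflexive space has an equivalent uniformly convex norm \cite{En}, and such a norm has uniform normal structure \cite{By}.

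Part (ii) follows from the equality $N=N_f$, Lemma \ref{lem:finite}(i) and the inclusion $X\subset X_\U$. Part (iii) follows from (ii) and the theorem of Casini and Maluta quoted in the introduction.
\end{proof}

\section{Uniform normal structure in Lebesgue--Bochner spaces}

Fix $1<p<\infty$. Let $j_p(X)$ be the largest constant such that
\begin{equation}\label{eq:jensen}
j_p(X)\,\E\|\xi-\E\xi\|^p\le\E\|\xi-\xi'\|^p
\end{equation}
for every random vector $\xi$ in $X$ with finitely many values, where $\xi'$ is an independent copy of $\xi$. Jensen's inequality gives $j_p(X)\ge1$. Constants of this kind were studied by Naor and Oleszkiewicz \cite{NO}. Inequalities like \eqref{eq:jensen} also underlie the known computation of $N(L_p)$; see \cite{Pr}. Theorem \ref{thm:main} allows us to use them with no assumption of reflexivity.

\begin{thm}\label{thm:moment}
For a Banach space $X$ the following are equivalent:
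\begin{enumerate}
\item[(1)] $X$ has uniform normal structure;
\item[(2)] every Banach space finitely representable in $X$ has normal structure;
\item[(3)] for some $n\ge2$ and $0<\eps<1$, $X$ contains no $\eps$-diametral $n$-tuple;
\item[(4)] $j_p(X)>1$.
\end{enumerate}
Moreover, whenever $L_p(\mu)$ is infinite-dimensional,
\[
N\big(L_p(\mu;X)\big)=j_p(X)^{1/p}.
\]
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2) is contained in Corollary \ref{cor:super}(ii).

(2)$\Rightarrow$(3). Suppose that (3) fails. For each $n\ge2$ take a $(1/n)$-diametral $n$-tuple $(y_i^n)_{i\le n}$, translated so that $y_1^n=0$, and put $y_i^n=0$ for $i>n$. Let $y_i$ be the class of $(y_i^n)_n$ in $X_\U$, where $\U$ is a free ultrafilter. Then $\|y_i-y_j\|\le1$, and every point of $\conv\{y_1,\dots,y_m\}$ is at distance $1$ from $y_{m+1}$. So $K=\overline{\conv}\{y_i:i\ge1\}$ has $r(K)=\diam K=1$, and (2) fails.

(3)$\Rightarrow$(4). For $y\in X$ choose $f_y\in X^*$ with $\|f_y\|\le1$ and $f_y(y)=\|y\|$, in such a way that $f_{\lambda y}=f_y$ for $\lambda>0$. Define
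\[
B(y,z)=\|y-z\|^p-\|y\|^p+p\|y\|^{p-1}f_y(z).
\]
Writing $h(s,t)=t^p-s^p-ps^{p-1}(t-s)$, we have
\begin{equation}\label{eq:B}
B(y,z)=h\big(\|y\|,\|y-z\|\big)+p\|y\|^{p-1}\big(\|y-z\|-f_y(y-z)\big).
\end{equation}
Both terms are nonnegative.

\medskip
\noindent\textbf{Claim.} \emph{There is $\delta>0$, depending only on $n,\eps,p$, such that}
\[
\sum_{i\ne j}B(y_i,y_j)\ge\delta\max_i\|y_i\|^p\qquad(y_1,\dots,y_n\in X).
\]

\begin{proof}[Proof of Claim]
Put $\eta=\eps/5$. The function $h$ is continuous on $[0,1]\times[0,2]$ and positive off the diagonal. Choose $0<\delta\le p2^{1-p}\eta$ so that, on this rectangle, $h(s,t)<\delta$ implies $|s-t|\le\eta$.

By homogeneity and relabelling we may assume that $\max_i\|y_i\|=\|y_1\|=1$. Suppose the sum is less than $\delta$. The first term of \eqref{eq:B} gives $\big|\|y_i-y_j\|-\|y_i\|\big|\le\eta$ for all $i\ne j$. Comparing with $y_1$, we get $\|y_j\|\ge1-2\eta>1/2$ for all $j$. Hence
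\[
1-3\eta\le\|y_i-y_j\|\le1+\eta\qquad(i\ne j).
\]
The second term of \eqref{eq:B} now gives $f_{y_i}(y_i-y_j)\ge1-4\eta$ for $i\ne j$. So $y_i$ is at distance at least $1-4\eta$ from the convex hull of the other points. Since $(1-4\eta)/(1+\eta)\ge1-\eps$, the tuple $(y_i/(1+\eta))$ is $\eps$-diametral. This contradicts (3).
\end{proof}

In proving \eqref{eq:jensen} we may assume that $\E\xi=0$. Let $\xi_1,\dots,\xi_n$ be independent copies of $\xi$. For $i\ne j$, independence gives
\[
\E B(\xi_i,\xi_j)=\E\|\xi-\xi'\|^p-\E\|\xi\|^p.
\]
Taking expectations in the Claim, we obtain
\begin{equation}\label{eq:gap}
j_p(X)\ge1+\frac{\delta}{n(n-1)}.
\end{equation}

(4)$\Rightarrow$(1). Let $P=\conv\{y_1,\dots,y_m\}$. The function $\sum_i\lambda_i\|y_i-z\|^p$ is continuous, convex in $z\in P$, and affine in the probability vector $\lambda\in\R^m$. By the minimax theorem there is $\lambda$ with
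\[
r(P)^p=\min_{z\in P}\sum_i\lambda_i\|y_i-z\|^p.
\]
Let $\xi$ take the value $y_i$ with probability $\lambda_i$. Then
\[
r(P)^p\le\E\|\xi-\E\xi\|^p\le(\diam P)^p/j_p(X).
\]
Together with Theorem \ref{thm:main}, this shows that every Banach space satisfies
\begin{equation}\label{eq:Nj}
N(X)=N_f(X)\ge j_p(X)^{1/p}.
\end{equation}

It remains to prove the formula. Integrating \eqref{eq:jensen} with respect to $\mu$ gives $j_p(L_p(\mu;X))\ge j_p(X)$. Hence $N(L_p(\mu;X))\ge j_p(X)^{1/p}$ by \eqref{eq:Nj}.

For the reverse inequality, let $\xi$ be nonconstant, and realize independent copies $\xi_1,\dots,\xi_n$ on a finite probability space $\Omega$. Since $L_p(\mu)$ is infinite-dimensional, $L_p(\Omega;X)$ embeds isometrically in $L_p(\mu;X)$. The polytope $P=\conv\{\xi_1,\dots,\xi_n\}$ has diameter $\|\xi-\xi'\|_{L_p}$. For a convex combination $z=\sum\lambda_j\xi_j$ we have
\[
\E(\xi_i-z\mid\xi_i)=(1-\lambda_i)(\xi_i-\E\xi).
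\]
Conditional expectations are contractions, and some $\lambda_i$ is at most $1/n$. Therefore $r(P)\ge(1-1/n)\|\xi-\E\xi\|_{L_p}$. Let $n\to\infty$ and take the infimum over $\xi$ to get $N(L_p(\mu;X))\le j_p(X)^{1/p}$.
\end{proof}

In particular, $L_p(\mu;X)$ has uniform normal structure if and only if $X$ does. For ordinary normal structure the corresponding statement is due to Smith and Turett \cite{ST}. The proof also gives a uniform version of Theorem \ref{thm:main}.

\begin{cor}
For every $c>1$ there is an integer $m$ with the following property. Every Banach space $X$ with $N(X)\ge c$ has a norm $\|\cdot\|'$ such that $\|x\|\le\|x\|'\le m\|x\|$ for all $x$, and whose modulus of convexity is at least $(t/2)^m/m$ for $0<t\le2$.
\end{cor}

\begin{proof}
Suppose that for each $m$ some space $X_m$ with $N(X_m)\ge c$ has no such norm. Fix $n$ and $\eps$ with $(1-1/n)(1-\eps)>1/c$. By Lemma \ref{lem:radius}, no $X_m$ contains an $\eps$-diametral $n$-tuple. Then \eqref{eq:gap} gives $\inf_mj_2(X_m)>1$.

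Summing \eqref{eq:jensen} over the coordinates, we see that $Z=(\sum\oplus X_m)_{\ell_2}$ has $j_2(Z)>1$. By Theorems \ref{thm:moment} and \ref{thm:main}, $Z$ is superreflexive. Pisier's theorem \cite{Pi} states that every superreflexive space has an equivalent norm whose modulus of convexity is at least $bt^q$, for some $b>0$ and $q<\infty$. So $Z$ has a norm as in the statement for some $m$. Restricting it to $X_m$ gives a contradiction.
\end{proof}

\end{document}
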